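\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Ex}{Example}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ddd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}

\title{Cubic surfaces and solution of the Eisenhart--St\"ackel problem\\ for non-commuting Killing tensors in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe, near almost every point, all three-dimensional Riemannian metrics whose geodesic flows are Liouville integrable by integrals quadratic in momenta. We do not assume that the corresponding Killing $(1,1)$-tensors commute. Such a system either is of St\"ackel type, or has a Killing vector field preserving all the integrals, or is given by an algebraic formula in terms of a cubic surface with a marked point in the ambient projective space. The surface may be arbitrary, which gives a family of integrable geodesic flows with seven moduli. This family is characterised in all signatures. Normal forms for the systems with a Killing vector field complete the classification.
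\end{abstract}

\section{Introduction}

We study collections of $n$ functionally independent Poisson commuting functions
\begin{equation}\label{eq:F}
F_i:T^*\mathsf M^n\to\R,\qquad F_i(x,p)=\tfrac12\,h_i(p,p),\qquad i=1,\dots,n,
\end{equation}
quadratic in momenta. If $h_1$ is the inverse of a metric $g$, then the operators $K_i=h_ih_1^{-1}$ are Killing $(1,1)$-tensors of $g$, and the geodesic flow of $g$ is Liouville integrable.

The classical source of such systems is the construction of P.~St\"ackel \cite{St}, and L.~Eisenhart \cite{Ei} asked when it is the only one. By E.~Kalnins and W.~Miller \cite{KM}, see also \cite{AM}, this is so whenever the operators $K_i$ are simultaneously diagonalisable at each point. Recently A.~Bolsinov, A.~Konyaev and V.~Matveev \cite{BKM1,BKM2} allowed Jordan blocks and described all nondegenerate systems satisfying
\begin{equation}\label{eq:comm}
K_iK_j=K_jK_i,\qquad i,j=1,\dots,n.
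\end{equation}

Condition \eqref{eq:comm} is automatic for $n=2$, but it fails already for $n=3$, and several kinds of examples are known. The first comes from non-orthogonal separation of variables \cite{Be}. The second is obtained from two-dimensional systems with a magnetic field \cite{FF,Ye,MS1,MS2}, by treating the charge as a third momentum. The third is the Hitchin system for rank two bundles of even degree on a curve of genus two \cite{vGP}. To the best of our knowledge, systems \eqref{eq:F} have not been described without \eqref{eq:comm} in any dimension $n\ge3$.

In this paper we remove this assumption for $n=3$. The commutator $[K_2,K_3]$ is skew-adjoint, so it has an axial vector $\zeta$. We call
$$
r=\dim\operatorname{Span}(\zeta,K_2\zeta,K_3\zeta)\in\{0,1,2,3\}
$$
the \emph{rank} of the system. Condition \eqref{eq:comm} means $r=0$, whereas a generic triple of quadratic forms has $r=3$.

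Our main result, Theorem \ref{t2}, describes all systems of rank three, in any signature. Take a cubic form $\mathcal C(p_1,p_2,p_3,w)$, that is, a cubic surface, and consider its plane sections $C_x(p)=\mathcal C(p,\,x_1p_1+x_2p_2+x_3p_3)$. Then the functions
$$
F_i=\frac1{48}\,\frac{\partial}{\partial p_i}\Bigl(\Hess C_x-2\tau(x)\,C_x\Bigr),\qquad i=1,2,3,
$$
Poisson commute. Here $\Hess$ is the Hessian determinant in $p$, and $\tau(x)$ is a simple root of a Weierstrass polynomial of the curve $C_x=0$. Conversely, every smooth system of rank three has this form in suitable coordinates. In particular, it is algebraic and depends on finitely many constants, in contrast to St\"ackel systems.

The closest earlier result is due to N.~Hitchin \cite{Hi}. He observed that, for the genus two system mentioned above, the curves $\det\sum\gamma_ih_i(x)=0$ are plane sections of a fixed cubic surface with a node. These systems have three moduli. Theorem \ref{t2} shows that the cubic surface is forced by Poisson commutativity alone and that it need not be singular. The resulting family has seven moduli, and we have not found its general member in the literature.

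For Riemannian metrics we also treat the remaining ranks. A system of rank two has a Killing vector field preserving the integrals and belongs to one of two families (Theorem \ref{t3}). We claim no novelty for the examples in this case. Their prototypes, including the Clebsch, Schottky--Manakov and Steklov tops, appear in \cite{Ye,MS1,MS2}, and a classification under a meromorphy assumption is given in \cite{Ma}. A system of rank one has two commuting Killing vector fields (Theorem \ref{t4}). Theorem \ref{t5} collects these results into a classification of quadratically integrable Riemannian metrics in dimension three. All statements are local. Ranks one and two in indefinite signature are not classified here.

The starting point of the proof is an elementary identity: the commutator of two Poisson commuting Killing tensors is divergence free. In dimension three it produces a closed $1$-form. Since any nondegenerate combination of $h_1,h_2,h_3$ may serve as the inverse metric, we get a whole family of closed $1$-forms, and this family recovers both the coordinates $x_i$ and the cubic surface.

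The paper is organised as follows:
\begin{itemize}
\item Section \ref{s2} introduces the rank and the family of closed $1$-forms.
\item Section \ref{s3} constructs integrable systems from cubic surfaces and proves that there are no other systems of rank three.
\item Section \ref{s4} deals with rank two.
\item Section \ref{s5} deals with rank one and contains the classification theorem.
\end{itemize}

\section{The commutator of Killing tensors and the rank}\label{s2}

From now on $\dim\mathsf M=3$, all objects are $C^\infty$, and $\{f,g\}=\sum(f_{p_a}g_{x_a}-f_{x_a}g_{p_a})$. For $\gamma\in\R^3$ we write $F_\gamma=\sum\gamma_iF_i$ and $h_\gamma=\sum\gamma_ih_i$, and regard $h_\gamma$ as a map $T^*\mathsf M\to T\mathsf M$. A \emph{quadratic system} is a Poisson commuting triple \eqref{eq:F} such that at every point some $h_\gamma$ is nondegenerate. After a constant linear change of the $F_i$, we may assume locally that $h_1$ is nondegenerate. The system is \emph{Riemannian} if $h_1$ is positive definite.

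Fix a volume form $\mu$. In a unimodular frame, set $\Delta(\gamma)=\det h_\gamma$, and assign to a bivector $\pi$ the $1$-form $(*\pi)_a=\frac12\varepsilon_{abc}\pi^{bc}$. For $\gamma\ne0$ choose $\gamma',\gamma''$ with $\det(\gamma,\gamma',\gamma'')=1$ and define
\begin{equation}\label{eq:theta}
\theta(\gamma)=*\bigl(h_{\gamma'}\adj(h_\gamma)\,h_{\gamma''}-h_{\gamma''}\adj(h_\gamma)\,h_{\gamma'}\bigr),
\end{equation}
where $\adj$ is the adjugate matrix. This $1$-form does not change if we add multiples of $\gamma$ to $\gamma',\gamma''$ or transform this pair by $\mathrm{SL}_2$, so it depends on $\gamma$ only. If $\mu$ is multiplied by a function $\lambda$, then $\Delta$ is multiplied by $\lambda^2$ and $\theta$ by $\lambda^3$. We write $\theta_i=\theta(e_i)$, where $e_1,e_2,e_3$ is the standard basis.

The first lemma is purely algebraic. It is a version of the classical theory of nets of conics; compare \cite{Ot}.

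\begin{Lemma}\label{l:alg}
At every point the following holds.
\begin{enumerate}
\item $\theta(\gamma)$ is linear in $\gamma$.
\item $h_\gamma\theta(\gamma')=h_{\gamma'}\theta(\gamma)$ for all $\gamma,\gamma'$.
\item $\theta=0$ if and only if $[K_2,K_3]=0$. If $\theta\ne0$, then $h_1,h_2,h_3$ are linearly independent, and every linear map $\R^3\to T_x^*\mathsf M$ with property $2$ is proportional to $\theta$.
\item If $h_{\gamma'}\xi=h_{\gamma''}\xi=0$ for independent $\gamma',\gamma''$ and a covector $\xi\neq0$, then all $\theta(\gamma)$ are proportional to $\xi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The function $\theta(\gamma)$ is homogeneous of degree one. Taking $\gamma'=e_2/\gamma_1$ and $\gamma''=e_3$, we see that $\gamma_1\theta(\gamma)$ is polynomial. So is $\gamma_2\theta(\gamma)$, and the first statement follows.

For the second statement it suffices to consider independent $\gamma,\gamma'$ with $h_\gamma$ nondegenerate. After complexification we may assume that $h_\gamma$ is the identity matrix $I$. Put $A=h_{\gamma'}$, $B=h_{\gamma''}$ and $\pi=AB-BA$, so that $\theta(\gamma)=*\pi$. Since $\adj(I+sA)=I+s(\tr A\cdot I-A)+O(s^2)$, differentiating $\theta(\gamma+s\gamma')$ at $s=0$ gives
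$$
\theta(\gamma')=*(\tr A\cdot\pi-A\pi-\pi A)=A(*\pi),
$$
as required.

Next, $\theta_1=\Delta(e_1)*([K_2,K_3]h_1)$. For any linear map $\tilde\theta$ with property 2 we have $\tilde\theta_j=h_1^{-1}h_j\tilde\theta_1$, and $\tilde\theta_1$ lies in the kernel of the bivector $[K_2,K_3]h_1$. This kernel is one-dimensional unless the bivector vanishes. If the $h_i$ are dependent, then $K_2$ and $K_3$ commute. This proves the third statement.

Under the assumption of the last statement, the bivector in \eqref{eq:theta} annihilates $\xi$, so $\theta(\gamma)\wedge\xi=0$.
\end{proof}

The \emph{rank} $r$ of the system at $x$ is the rank of $\theta:\R^3\to T_x^*\mathsf M$. Since $h_1\theta_i=K_i\zeta$ for $\zeta=h_1\theta_1$, this agrees with the definition in the Introduction. The rank is locally constant on an open dense subset.

\begin{Theorem}\label{t1}
Let $K,L$ be Poisson commuting Killing tensors of a metric of any dimension and signature. Then the bivector $[K,L]^{ab}$ is divergence free. Consequently, for a quadratic system in dimension three, the $1$-form $|\Delta(\gamma)|^{-3/2}\theta(\gamma)$ is closed wherever $\Delta(\gamma)\ne0$, and for all $\gamma\in\R^3$
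\begin{equation}\label{eq:key}
2\Delta(\gamma)\,\ddd\theta(\gamma)=3\,\ddd\Delta(\gamma)\wedge\theta(\gamma),\qquad \theta(\gamma)\wedge\ddd\theta(\gamma)=0 .
\end{equation}
Identities \eqref{eq:key} hold at a point $x$ as soon as the brackets $\{F_i,F_j\}$ vanish on $T_x^*\mathsf M$.
\end{Theorem}

\begin{proof}
The trace of the Killing equation is $\nabla_dK^{db}=-\frac12\nabla^b\tr K$, and similarly for $L$. The commutation condition reads $K^{d(a}\nabla_dL^{bc)}-L^{d(a}\nabla_dK^{bc)}=0$. Contracting it with $g_{bc}$, we obtain
$$
K^{da}\nabla_d\tr L+2K^{db}\nabla_dL^a_b-L^{da}\nabla_d\tr K-2L^{db}\nabla_dK^a_b=0 .
$$
By the traced Killing equations, the left hand side equals $2\nabla_d\bigl(K^{db}L_b^a-L^{db}K_b^a\bigr)$. This proves the first claim.

Apply it to the metric $h_\gamma^{-1}$ and the Killing tensors $h_{\gamma'}h_\gamma^{-1}$, $h_{\gamma''}h_\gamma^{-1}$. A bivector is divergence free if and only if its contraction with the metric volume form $|\Delta(\gamma)|^{-1/2}\mu$ is closed. In our case this contraction is $\pm|\Delta(\gamma)|^{-3/2}\theta(\gamma)$. We get the first identity in \eqref{eq:key}, and its wedge product with $\theta(\gamma)$ gives the second. Both are polynomial in $\gamma$, so they hold for all $\gamma$. Finally, the computation used the brackets only over the point under consideration.
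\end{proof}

We will also need the following observation, in which $n\geq 2$.

\begin{Lemma}\label{l:taylor}
Let $I(x,\gamma)$ be a form of degree $k$ in $\gamma\in\R^n$, with coefficients smooth on a domain in $\R^n(x)$. If $\ddd I\wedge\sum\gamma_i\ddd x_i=0$, then $I=\mathcal I(\gamma,x\cdot\gamma)$ for a form $\mathcal I$ of degree $k$ in $n+1$ variables with constant coefficients.
\end{Lemma}

\begin{proof}
The relations $\gamma_b\partial_aI=\gamma_a\partial_bI$ give $\partial_aI=\gamma_aI_1$, where $I_1$ has degree $k-1$. By the symmetry of second derivatives, $I_1$ satisfies the same hypothesis. Iterating, we get forms $I_j$ of degree $k-j$, with $I_0=I$ and $I_{k+1}=0$. Taylor's formula gives $I=\sum_j\frac1{j!}I_j(x^0,\gamma)\bigl((x-x^0)\cdot\gamma\bigr)^j$.
\end{proof}

\section{Systems of rank three and cubic surfaces}\label{s3}

For a ternary cubic form $\Phi(p)$, put $\Hess\Phi=\det(\partial^2\Phi/\partial p_i\partial p_j)$. Recall that the $\mathrm{SL}_3$-invariants of $\Phi$ are generated by the Aronhold invariants $\sS$ and $\sT$, of degrees $4$ and $6$. Recall also that a generic complex cubic is $\mathrm{SL}_3$-equivalent to a Hesse form
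\begin{equation}\label{eq:hesse}
\Phi=\tfrac a6\,(p_1^3+p_2^3+p_3^3)+m\,p_1p_2p_3,
\end{equation}
see \cite[Chapter 3]{Do}. We normalise the invariants so that on \eqref{eq:hesse}
$$
\sS=a^3m-m^4,\qquad \sT=a^6-20a^3m^3-8m^6 .
$$

\begin{Theorem}\label{t2}
Let $\mathcal C(p_1,p_2,p_3,w)$ be a real cubic form and $C_x(p)=\mathcal C(p,x\cdot p)$. On a domain in $\R^3(x_1,x_2,x_3)$, let $\tau(x)$ be a smooth function which at each point is a simple root of
\begin{equation}\label{eq:tau}
4\tau^3+12\,\sS(C_x)\,\tau-\sT(C_x)=0 .
\end{equation}
Set
\begin{equation}\label{eq:main}
\Phi=\tfrac1{48}\bigl(\Hess C_x-2\tau C_x\bigr),\qquad F_i=\frac{\partial\Phi}{\partial p_i},\quad i=1,2,3 .
\end{equation}
Then:
\begin{enumerate}
\item $F_1,F_2,F_3$ are functionally independent and form a quadratic system of rank three.
\item Every quadratic system, of any signature, has the form \eqref{eq:main} in suitable coordinates near each point of rank three.
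\item These coordinates are unique up to $\tilde x=\lambda x+b$ with $\lambda\in\R\setminus\{0\}$, $b\in\R^3$. The corresponding cubic forms satisfy $\tilde{\mathcal C}(p,\lambda w+b\cdot p)=\lambda^{2/3}\mathcal C(p,w)$.
\item The functions $F_i+V_i(x)$ Poisson commute if and only if $V_i=\lambda x_i+b_i$ with constant $\lambda,b_i$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We first explain the algebraic meaning of \eqref{eq:tau} and \eqref{eq:main}. For a real cubic $\Phi$ with $\sS(\Phi)\ne0$ put
$$
\mathcal H(\Phi)=\sS(\Phi)^{-2/3}\Hess\Phi,
$$
using the real cube root.

\begin{Lemma}\label{l:hess}
The map $\Phi\mapsto(C,\tau)=\bigl(\mathcal H(\Phi),\,\sT(\Phi)\sS(\Phi)^{-4/3}\bigr)$ is a bijection from $\{\sS\ne0\}$ onto the set of pairs in which $\tau$ is a simple real root of $4\tau^3+12\sS(C)\tau-\sT(C)$. Its inverse is $\Phi=\frac1{48}(\Hess C-2\tau C)$. In particular, $\mathcal H$ is a local diffeomorphism.
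\end{Lemma}

\begin{proof}
The Hessian of \eqref{eq:hesse} is again a Hesse form, with parameters $(-6am^2,\,a^3+2m^3)$. Substitution gives the classical identities
$$
\Hess\Hess\Phi=48\sS^2\Phi+2\sT\Hess\Phi,\quad \sS(\Hess\Phi)=-\sT^2-48\sS^3,\quad \sT(\Hess\Phi)=-8\sT^3-576\sS^3\sT ,
$$
where $\sS=\sS(\Phi)$ and $\sT=\sT(\Phi)$. By equivariance and density they hold for all cubics. With $\sigma=\sS(\Phi)^{1/3}$, they become
$$
\Hess C=48\Phi+2\tau C,\qquad \sS(C)=-\tau^2-48\sigma,\qquad \sT(C)=-8\tau^3-576\sigma\tau .
$$
Eliminating $\sigma$, we see that $\tau$ is a root of the polynomial in the statement. The derivative of this polynomial at $\tau$ is $-576\sigma\ne0$. The first relation gives the formula for $\Phi$, so our map is injective and its image is ten-dimensional.

The hypersurface $4\tau^3+12\sS(C)\tau-\sT(C)=0$ is irreducible over $\C$, since a polynomial root $\tau(C)$ would be a nonzero invariant of degree two. Hence the image is Zariski dense in it. On this hypersurface define $\Phi=\frac1{48}(\Hess C-2\tau C)$ and $\sigma=-\frac1{48}(\sS(C)+\tau^2)$. The polynomial identities
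$$
\sS(\Phi)=\sigma^3,\qquad \Hess\Phi=\sigma^2C,\qquad \sT(\Phi)=\sigma^4\tau
$$
hold on the image, and therefore everywhere. For a simple root we have $\sigma\ne0$, which proves surjectivity. A simple root depends analytically on $C$, so $\mathcal H$ has analytic local inverses.
\end{proof}

\begin{Lemma}\label{l:polar}
If $F_i=\partial\Phi/\partial p_i$ for a cubic form $\Phi$ in $p$, and $\mu=v\,\ddd x_1\wedge\ddd x_2\wedge\ddd x_3$, then
$$
\Delta(\gamma)=v^2\,(\Hess\Phi)(\gamma),\qquad \theta(\gamma)=-v^3\,\sS(\Phi)\sum\gamma_i\,\ddd x_i .
$$
\end{Lemma}

\begin{proof}
The matrix $h_\gamma$ is the matrix of second derivatives of $\Phi$ at $p=\gamma$, which gives the first formula. By equivariance and cyclic symmetry, it is enough to check the second one for the form \eqref{eq:hesse}, $v=1$ and $\gamma=e_1$. In this case
$$
\adj h_1=\begin{pmatrix}-m^2&0&0\\0&0&-am\\0&-am&0\end{pmatrix},\quad
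h_2=\begin{pmatrix}0&0&m\\0&a&0\\m&0&0\end{pmatrix},\quad
h_3=\begin{pmatrix}0&m&0\\m&0&0\\0&0&a\end{pmatrix}.
$$
The only nonzero off-diagonal entries of $h_2\adj(h_1)h_3$ are $-a^3m$ in position $(2,3)$ and $-m^4$ in position $(3,2)$. Hence $\theta_1=(m^4-a^3m)\,\ddd x_1$.
\end{proof}

We start with the second statement of the theorem. The forms $\theta_1,\theta_2,\theta_3$ are a coframe. Expand $\ddd\theta_i$ in the basis $\theta_2\wedge\theta_3$, $\theta_3\wedge\theta_1$, $\theta_1\wedge\theta_2$. The second identity in \eqref{eq:key} says that the matrix of coefficients is skew-symmetric. Equivalently,
\begin{equation}\label{eq:omega}
\ddd\theta_i=\omega\wedge\theta_i,\qquad i=1,2,3,
\end{equation}
for one $1$-form $\omega$. Then $\ddd\omega\wedge\theta_i=0$ for all $i$, so $\omega$ is closed. By rescaling $\mu$ we make all $\theta_i$ closed, and we take coordinates with $\theta_i=\ddd x_i$.

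By Lemma \ref{l:alg}(2), $h_i(\ddd x_j,\ddd x_k)$ is symmetric in $i,j,k$. Hence $F_i=\partial\Phi/\partial p_i$ for a cubic form $\Phi$. Lemma \ref{l:polar} gives $v^3\sS(\Phi)=-1$, so that $\sS(\Phi)\ne0$ and $\Delta=\mathcal H(\Phi)$. The first identity in \eqref{eq:key} now reads
\begin{equation}\label{eq:sweep}
\ddd\,\mathcal H(\Phi)(\gamma)\wedge\sum\gamma_i\,\ddd x_i=0 .
\end{equation}
By Lemma \ref{l:taylor}, $\mathcal H(\Phi)=C_x$ for some cubic form $\mathcal C$. Lemma \ref{l:hess} then yields \eqref{eq:tau} and \eqref{eq:main}.

We deduce the first statement from this argument by counting dimensions. Fix a point $x^0$ and a cubic $\Phi^0$ with $\sS(\Phi^0)\ne0$. Consider all triples of quadratic functions, not necessarily commuting, with $F_i(x^0,p)=\partial\Phi^0/\partial p_i$. Their first derivatives $\partial_{x_a}F_i(x^0,p)$ form a vector space $\mathcal J$ of dimension $3\cdot3\cdot6=54$. It has the following three subspaces.
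\begin{itemize}
\item $\mathcal J_0$ is defined by the vanishing of the three brackets on $T^*_{x^0}\R^3$. The brackets are cubic forms in $p$ that depend linearly on the element of $\mathcal J$. Hence $\dim\mathcal J_0\ge54-30=24$.
\item A coordinate change $x\mapsto x+O(|x-x^0|^2)$ translates $\mathcal J$ by a vector that depends linearly on the second derivatives of the change. These vectors form a subspace $\mathcal G$ with $\dim\mathcal G\le18$.
\item $\mathcal P$ consists of the collections $\partial_{x_a}F_i=\partial\Psi_a/\partial p_i$, where the cubics $\Psi_a$ satisfy $D\mathcal H(\Phi^0)\Psi_a=p_aQ$, $a=1,2,3$, for some quadratic form $Q(p)$. By Lemma \ref{l:hess}, $\dim\mathcal P=6$.
\end{itemize}

We claim that $\mathcal J_0\subset\mathcal P+\mathcal G$. Take a triple representing an element of $\mathcal J_0$. By Theorem \ref{t1}, identities \eqref{eq:key} hold at $x^0$. By Lemma \ref{l:polar}, the $\theta_i(x^0)$ equal $\ddd x_i$ up to a common nonzero factor. Hence \eqref{eq:omega} holds at $x^0$, and we can choose $\mu$ so that $\theta_i=\ddd x_i$ and $\ddd\theta_i=0$ at this point. A quadratic change of coordinates then gives $\theta_i=\ddd x_i+O(|x-x^0|^2)$. As above, $F_i=\partial\Phi/\partial p_i$ and $\Delta=\mathcal H(\Phi)$, now up to terms of second order in $x-x^0$. Therefore \eqref{eq:sweep} holds at $x^0$. This means that the transformed element lies in $\mathcal P$, and the claim is proved.

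Since $\dim(\mathcal P+\mathcal G)\le24\le\dim\mathcal J_0$, the inclusion is an equality. In particular, $\mathcal P\subset\mathcal J_0$.

For the functions \eqref{eq:main} we have $\sS(\Phi)\ne0$ and $\mathcal H(\Phi)=C_x$ by Lemma \ref{l:hess}. Moreover, $\partial_{x_a}C_x=p_a\,\mathcal C_w(p,x\cdot p)$. So at every point their first derivatives belong to $\mathcal P$, and they Poisson commute. Also $C_x\ne0$, because $\tau$ is a simple root. Thus $\det(\partial F_i/\partial p_j)=\Hess\Phi$ is a nonzero form, which gives functional independence and the nondegeneracy of a generic $h_\gamma$. The rank is three by Lemma \ref{l:polar}.

To prove the third statement, let $x$ and $\tilde x$ be two coordinate systems as in the theorem. By Lemma \ref{l:polar}, $\ddd\tilde x_i=\lambda\,\ddd x_i$ for one function $\lambda$, which is then necessarily constant. We have $\tilde\Phi(\tilde x,p)=\lambda^2\Phi(x,p)$, and $\mathcal H$ is homogeneous of degree $1/3$. This gives the transformation rule.

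Finally, $F_i+V_i$ commute if and only if $h_i\,\ddd V_j=h_j\,\ddd V_i$. By Lemma \ref{l:alg}(3) this means $\ddd V_i=\lambda\,\ddd x_i$, and again $\lambda$ is constant.
\end{proof}

\begin{Remark}\label{r:moduli}
A constant linear change of the $F_i$ acts on $\mathcal C$ by a linear change of $p$ and a rescaling. In particular, $F_i\mapsto cF_i$ gives $\mathcal C\mapsto c^{1/3}\mathcal C$. Apart from the choice of the domain and of the root $\tau$, a system of rank three is therefore determined by the surface $\mathcal C=0$ and the point $(0:0:0:1)$, up to projective transformations. This leaves $19+3-15=7$ moduli.

By statement 3, a vector field preserving all $F_i$ generates projective automorphisms of the surface. So there are no such fields if the surface is smooth.
\end{Remark}

\begin{Ex}
Let $\Phi^0$ be the form \eqref{eq:hesse} with $a=1$ and $0<m<1$. Take
$$
\mathcal C=\mathcal H(\Phi^0)+w\,Q(p)+w^2\,l(p)+c\,w^3
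$$
with an arbitrary quadratic form $Q$, linear form $l$ and constant $c$, and choose $\tau$ so that $\Phi=\Phi^0$ at $x=0$. At this point $h_1+h_2+h_3$ has eigenvalues $1+2m,\,1-m,\,1-m$. Hence $F_1+F_2+F_3$ defines a Riemannian metric near $x=0$. This property is open in $\mathcal C$, so all seven moduli occur in Riemannian signature.
\end{Ex}

\begin{Ex}
For $\mathcal C=2wp_2p_3$ we obtain $\Phi=x_1^2\,(x\cdot p)\,p_2p_3$ in the domain $x_1\neq0$. The integrals are
$$
F_1=x_1^3p_2p_3,\quad F_2=x_1^2p_3(x_1p_1+2x_2p_2+x_3p_3),\quad F_3=x_1^2p_2(x_1p_1+x_2p_2+2x_3p_3).
$$
Their commutativity is easily checked by hand.
\end{Ex}

\section{Systems of rank two}\label{s4}

Systems of rank two are described by the following data on a surface, depending on an auxiliary variable $t$:
\begin{itemize}
\item a polynomial $q=(t-u_1)(t-u_2)$, where $u_1>u_2$ are functions on the surface;
\item a rational function $R=q_3/q$, $\deg_tq_3\le3$, with negative residues at $t=u_1$ and $t=u_2$;
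\item a $1$-form $\vartheta=\vartheta_0+t\vartheta_1$ with $\vartheta_0\wedge\vartheta_1\ne0$.
\end{itemize}
The differential $\ddd$ is always taken at fixed $t$. We call $(q,R,\vartheta)$ \emph{admissible} if
\begin{equation}\label{eq:W}
2q\,\ddd\vartheta=3\,\ddd q\wedge\vartheta,\qquad \ddd R\wedge\vartheta=0 .
\end{equation}
The first condition says that $|q|^{-3/2}\vartheta$ is closed.

Put $\delta=u_1-u_2$, $s_1=(t-u_2)/\delta$ and $s_2=(u_1-t)/\delta$. There are unique functions $V_1,V_2$ and $\alpha,\beta>0$ with
\begin{equation}\label{eq:R}
R=s_1V_1+s_2V_2+\alpha^2\frac{s_1^2}{s_2}-\beta^2\frac{s_2^2}{s_1}.
\end{equation}
We will see that admissible data determine coordinates $x_1,x_2$ by the relation
\begin{equation}\label{eq:vartheta}
\vartheta=\delta^2\,(\alpha s_1\,\ddd x_1+\beta s_2\,\ddd x_2).
\end{equation}
Add a third coordinate $x_3$ and define $H$ and $F$ from the identity in $t$
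\begin{equation}\label{eq:HF}
tH-F=s_1\bigl(p_1^2+2\alpha p_2p_3+V_1p_3^2\bigr)+s_2\bigl(-p_2^2+2\beta p_1p_3+V_2p_3^2\bigr).
\end{equation}
Locally, $H+cp_3^2$ is positive definite for large $c$.

\begin{Theorem}\label{t3}
\begin{enumerate}
\item For admissible data, the functions $H,F,p_3^2$ Poisson commute. Every Riemannian quadratic system of constant rank two is locally spanned by such a triple.
\item Data $(q,R,\vartheta)$ as above are admissible if they have one of the following two forms. Conversely, admissible data have one of these forms near each point of an open dense subset.
\begin{enumerate}
\item[\rm(a)] There are coordinates $y_0,y_1$ and polynomials $\mathcal Q(t,w)$, $\mathcal C(t,w)$ with constant coefficients, of degrees at most $2$ and $3$, such that for $w=y_0+ty_1$
$$
q=\mathcal Q/\lambda,\qquad R=\mathcal C/\mathcal Q,\qquad\vartheta=|\lambda|^{-3/2}(\ddd y_0+t\,\ddd y_1).
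$$
Here $\lambda$ is the coefficient of $t^2$ in $\mathcal Q(t,y_0+ty_1)$.
\item[\rm(b)] There are polynomials $P(t)\ne0$ and $\Xi(t)$ with constant coefficients, of degrees at most $5$ and $6$, and a polynomial $\varphi$ in $t$ of degree at most $4$ with variable coefficients, such that
$$
\varphi^2-\Xi q=2Pq_3,\qquad 2q\,\ddd\varphi-\varphi\,\ddd q=2P\vartheta .
$$
\end{enumerate}
\end{enumerate}
\end{Theorem}

\begin{Remark}
The identities in (b) are solved by interpolation. Suppose that $P$ has five simple roots $\mu_j$, different from $u_1,u_2$. Then the identities say that $\varphi(\mu_j)=k_j\sqrt{q(\mu_j)}$ for constants $k_j$ with $k_j^2=\Xi(\mu_j)$. This determines $\varphi$, and $u_1,u_2$ serve as coordinates. Multiple roots and roots at infinity lead to Hermite interpolation.

If one root of $q$ is a constant $\mu$ and the other, $u$, is not, then $\varphi=(t-\mu)\varphi_3$ and $P=(t-\mu)^2P_3$. In this case $\varphi_3(t-u)^{-1/2}$ is constant modulo $P_3$, which determines $\varphi_3$ up to a multiple of $P_3$. This multiple and $u$ serve as coordinates.
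\end{Remark}

\begin{proof}
We first find the Killing vector field.

\begin{Lemma}\label{l:killing}
For a Riemannian system of constant rank two, some constant combination of the $F_i$ is the square of a nowhere vanishing linear function $Z$, and $\{Z,F_i\}=0$ for all $i$.
\end{Lemma}

\begin{proof}
Let $\gamma^0(x)$ span $\ker\theta$. By Lemma \ref{l:alg}, the form $h_{\gamma^0}$ is nonzero and annihilates the two-dimensional image of $\theta$. So we can normalise $\gamma^0$ to have $F_{\gamma^0(x)}=Z^2$, with $Z$ linear in momenta.

At a given point, take coordinates in which $Z=p_3$. The restrictions of the $F_\gamma$ to the plane $p_3=0$ span a two-dimensional space. Otherwise two independent forms $F_\gamma$ would be divisible by $p_3$ and would have a common kernel, contrary to Lemma \ref{l:alg}(4). This space contains a definite form, so it can be diagonalised. After completing squares, the $F_\gamma$ at our point are spanned by
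$$
p_3^2,\qquad p_1^2+2\alpha p_2p_3,\qquad p_2^2+2\beta p_1p_3 .
$$
Here $\alpha\beta\ne0$, again by Lemma \ref{l:alg}(4).

For constant $\gamma$ we have $\{F_\gamma,Z^2\}=\sum_a(\partial F_\gamma/\partial p_a)\,F_{\partial_a\gamma^0}$, and the left hand side vanishes for $Z=0$. Let $n_a$ be the restriction of $F_{\partial_a\gamma^0}$ to $p_3=0$. It is a combination of $p_1^2$ and $p_2^2$, and
$$
p_1n_1+\alpha p_2n_3=0,\qquad p_2n_2+\beta p_1n_3=0 .
$$
The first equation gives $n_1=n_3=0$, and the second gives $n_2=0$. Hence each $\partial_a\gamma^0$ is proportional to $\gamma^0$, so the direction of $\gamma^0$ is constant. After rescaling $Z$, we may assume that $\gamma^0$ is constant. Then $\{Z^2,F_i\}=0$, and therefore $\{Z,F_i\}=0$.
\end{proof}

Take coordinates with $Z=p_3$, and let $H=2F_1$, $F$ and $p_3^2$ span the system. The restrictions of $H$ and $F$ to $p_3=0$ are commuting, pointwise independent quadratic forms on the cotangent bundle of a surface, and the first is positive definite. By the classical theorem on Liouville metrics \cite[Chapter 11]{BF}, in suitable coordinates they equal
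$$
\frac{p_1^2+p_2^2}{u_1-u_2},\qquad\frac{u_2p_1^2+u_1p_2^2}{u_1-u_2},\qquad u_1=u_1(x_1)>u_2=u_2(x_2).
$$
By homogeneity we may now put $p_3=1$. Completing squares, we get
$$
E_1=u_1H-F=\tilde p_1^2+2\alpha\tilde p_2+V_1,\qquad E_2=u_2H-F=-\tilde p_2^2+2\beta\tilde p_1+V_2,
$$
where $\tilde p_k=p_k+A_k(x_1,x_2)$. This is the quasi-St\"ackel form of \cite{MS2}. As before, $\alpha\beta\ne0$. Changing the signs of $x_1,x_2$ if necessary, we assume $\alpha,\beta>0$.

Put $B=\partial_1A_2-\partial_2A_1$ and $\kappa=(\beta u_1'-\alpha u_2')/\delta$. Compute $\{E_1-cu_1,E_2-cu_2\}$ for a constant $c$, and then substitute $c=H=(E_1-E_2)/\delta$. The result is $-\delta\{H,F\}$. Explicitly,
\begin{equation}\label{eq:bracket}
-\tfrac\delta2\{H,F\}=b_1\tilde p_1^2+b_2\tilde p_2^2+b_3\tilde p_1+b_4\tilde p_2+b_5-2B(\tilde p_1\tilde p_2+\alpha\beta),
\end{equation}
where
\begin{gather*}
b_1=2\partial_1\beta+\kappa,\qquad b_2=2\partial_2\alpha+\kappa,\qquad b_5=\alpha\,\partial_2V_2-\beta\,\partial_1V_1+\kappa(V_1-V_2),\\
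b_3=\partial_1V_2+2\alpha\,\partial_2\beta-2\beta\kappa,\qquad b_4=\partial_2V_1-2\beta\,\partial_1\alpha+2\alpha\kappa .
\end{gather*}
Thus $B=0$. A shift of $x_3$ by a function of $x_1,x_2$ removes $A_1,A_2$, and we arrive at \eqref{eq:HF}.

Define $R$ and $\vartheta$ by \eqref{eq:R} and \eqref{eq:vartheta}. The kernel of $\vartheta$ is spanned by $D=\beta s_2\partial_1-\alpha s_1\partial_2$, and $Ds_2=-Ds_1=\kappa s_1s_2$. Differentiation gives
\begin{align}
2q\,\ddd\vartheta-3\,\ddd q\wedge\vartheta&=q\,\delta^2(s_2b_1-s_1b_2)\,\ddd x_1\wedge\ddd x_2,\label{eq:c1}\\
DR&=-\beta^2b_1\frac{s_2^3}{s_1}-\alpha^2b_2\frac{s_1^3}{s_2}+\beta b_3s_2^2-\alpha b_4s_1^2-b_5s_1s_2 .\label{eq:c2}
\end{align}
The five functions of $t$ on the right of \eqref{eq:c2} are linearly independent. So \eqref{eq:W} is equivalent to $b_1=\dots=b_5=0$, that is, to $\{H,F\}=0$.

To finish the proof of the first statement, we show that any admissible data can be written in the form \eqref{eq:vartheta} with $u_k=u_k(x_k)$. Take coordinates with $\vartheta(u_k)$ proportional to $\ddd x_k$, so that $\vartheta=\delta^2(\hat\alpha s_1\ddd x_1+\hat\beta s_2\ddd x_2)$ for some nonzero $\hat\alpha,\hat\beta$. The first equation of \eqref{eq:W} at $t=u_k$ gives $u_k=u_k(x_k)$. Then \eqref{eq:c1}, written with hats, gives $2\partial_2\hat\alpha=2\partial_1\hat\beta=-\hat\kappa$. The coefficients of $s_1^3/s_2$ and $s_2^3/s_1$ in $\hat DR=0$ give
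$$
\hat\alpha\,\partial_2(\alpha^2)+\hat\kappa\alpha^2=0,\qquad\hat\beta\,\partial_1(\beta^2)+\hat\kappa\beta^2=0 .
$$
Hence $\hat\alpha/\alpha$ depends only on $x_1$, and $\hat\beta/\beta$ only on $x_2$. Reparametrising $x_1$ and $x_2$, we make both ratios equal to one.

We proceed with the second statement. In case (a), $|q|^{-3/2}\vartheta=|\mathcal Q|^{-3/2}\ddd w$, and $R$ is a function of $t$ and $w$. In case (b), put $Y=\varphi q^{-1/2}$ for large $t$. Then $q^{-3/2}\vartheta=\ddd Y/P$ and $R=(Y^2-\Xi)/2P$. In both cases \eqref{eq:W} follows.

Conversely, let $(q,R,\vartheta)$ be admissible. Call a function $I$ of the point $x$ and of $t$ an \emph{invariant} if $\ddd I\wedge\vartheta=0$. Notice that a $1$-form which is polynomial in $t$ of degree $\le k$, and has zero wedge product with $\vartheta$, equals $\psi\vartheta$ for a polynomial $\psi$ of degree $\le k-1$.

Since $R$ is an invariant, $q\,\ddd q_3-q_3\,\ddd q=\varphi\vartheta$ with $\deg\varphi\le4$. In terms of $Y=\varphi q^{-1/2}$ and the closed form $\eta=q^{-3/2}\vartheta$, this reads $\ddd R=Y\eta$. Hence $Y$ is an invariant, and $2q\,\ddd\varphi-\varphi\,\ddd q=2P\vartheta$ with $\deg P\le5$. This reads $\ddd Y=P\eta$, so $P$ is also an invariant. Put
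$$
\Xi=Y^2-2PR=(\varphi^2-2Pq_3)/q .
$$
At $t=u_k$ we have $\varphi\vartheta=-q_3\,\ddd q$ and $2P\vartheta=-\varphi\,\ddd q$, so the numerator vanishes there. Thus $\Xi$ is a polynomial of degree $\le6$. Moreover, $\ddd\Xi=-2R\,\ddd P$.

If $\ddd P\equiv0$ and $P\ne0$, we are in case (b). If $P\equiv0$, then $\Xi$ is constant and $\Xi q=\varphi^2$. Either $\Xi\ne0$ and $u_1,u_2$ are among its roots, or $\varphi=0$ and $\ddd R=0$. In both situations $q$ does not depend on $x$, so it is an invariant. The remaining possibility is covered by the next lemma.

\begin{Lemma}\label{l:surface}
If $\ddd P\ne0$ on an open set $U$, then on some nonempty open subset of $U$ there is a function $\lambda(x)>0$ such that $\lambda q$ is an invariant.
\end{Lemma}

\begin{proof}
We take $U$ connected and shrink it when necessary. The idea, familiar from twistor theory, is to view the points of $U$ as rational curves on a complex surface.

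Let $A$ be a polynomial in $t$ of degree $\le k$. By \eqref{eq:W}, $A/q^m$ is an invariant if and only if $\ddd A\wedge\vartheta=\frac{2m}3A\,\ddd\vartheta$. This is a linear first order system on the coefficients of $A$. Its principal part at a point is the system of Lemma \ref{l:taylor} with $n=2$. Hence its prolonged symbols vanish beyond order $k$ and have total dimension $(k+1)(k+2)/2$. So the system is of finite type, and this number bounds the dimension of its solution space.

The $(m+1)^3$ invariants $t^aR^bP^c$ with $0\le a,b,c\le m$ have the form $A/q^m$ with $\deg A\le9m$. For large $m$ they are therefore linearly dependent. After shrinking $U$, all the curves
$$
c_x:\ t\mapsto\bigl(t,R(x,t),P(x,t)\bigr),\qquad x\in U,
$$
lie on one irreducible algebraic surface $\Sigma\subset\C^3$. Since $\ddd P=\psi\vartheta$ with $\psi\ne0$, the map $x\mapsto P(x,\cdot)$ is an immersion. So we may assume that these curves are pairwise distinct.

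Let $X$ be a smooth projective model of $\Sigma$ on which $t,R,P$ are morphisms to $\mathbb P^1$. Let $\Sigma^\circ\subset\Sigma$ be a nonempty Zariski open set that is identified with an open part of $X$. All but finitely many $c_x$ meet $\Sigma^\circ$. They lift to sections $\Gamma_x$ of the fibration $t:X\to\mathbb P^1$.

Choose $x^0$ and a real $t_0$ with $c_{x^0}(t_0)\in\Sigma^\circ$. The functions $R(\cdot,t_0)$ and $P(\cdot,t_0)$ are constant along the integral curve of $\ker\vartheta(t_0)$ through $x^0$. Thus uncountably many $\Gamma_x$ pass through one point of $X$. Two of them are homologous, so one of our sections $\Gamma$ has $\Gamma^2>0$.

A smooth projective surface containing a smooth rational curve of positive self-intersection is rational \cite[Proposition V.4.3]{BHPV}. Hence $H^1(X,\mathcal O_X)=0$, and the sequence $0\to\mathcal O_X\to\mathcal O_X(\Gamma)\to\mathcal O_\Gamma(\Gamma)\to0$ shows that $|\Gamma|$ has no base points. This linear system has degree one on the fibres of $t$, which are connected since there is a section. So the generic fibre has genus zero. Having a rational point, it is a projective line over $\C(t)$.

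Let $\mathcal D_R,\mathcal D_P$ be the polar divisors of $R,P$ on $X$, and let $d_R,d_P$ be their degrees on the generic fibre. We have $d_P>0$, since $\ddd P\ne0$. The divisor $d_P\mathcal D_R-d_R\mathcal D_P$ has degree zero on the generic fibre. Hence there is a rational function $G$ on $X$ with this divisor, up to components of finitely many fibres $t=t_j$ and $t=\infty$.

Restrict $G$ to $\Gamma_x$. The finite poles of $R(x,\cdot)$ are the simple poles $u_1,u_2$, while $P(x,\cdot)$ has none. Therefore
$$
G|_{\Gamma_x}=\nu(x)\,q(x,t)^{d_P}\prod_j(t-t_j)^{n_j(x)},\qquad \nu(x)\in\C\setminus\{0\},\quad n_j(x)\in\mathbb Z .
$$
The left hand side is a fixed rational expression in $t,R,P$. On a suitable open set of pairs $(x,t)$ it is thus a smooth nonvanishing invariant. Its logarithmic derivative in $t$ is continuous, so the $n_j$ are locally constant. Consequently $\nu$ is smooth and $\nu q^{d_P}$ is an invariant. It remains to take $\lambda=|\nu|^{1/d_P}$.
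\end{proof}

So, outside case (b), we may assume that $\lambda q$ is an invariant for some $\lambda>0$. Together with \eqref{eq:W}, this shows that $\lambda^{3/2}\vartheta$ is closed, that is, $\lambda^{3/2}\vartheta=\ddd y_0+t\,\ddd y_1$. The polynomials $\lambda q$ and $\lambda q_3=\lambda qR$ are invariants of degrees $\le2$ and $\le3$. By Lemma \ref{l:taylor} with $\gamma=(1,t)$, they equal $\mathcal Q(t,w)$ and $\mathcal C(t,w)$. This is case (a), and Theorem \ref{t3} is proved.
\end{proof}

\section{Systems of rank one and the classification theorem}\label{s5}

In rank one we recover only the known case of non-orthogonal separation with two ignorable coordinates \cite{Be}.

\begin{Theorem}\label{t4}
A Riemannian quadratic system of constant rank one is locally spanned, in suitable coordinates $s,y_1,y_2$, by
\begin{equation}\label{eq:r1}
p_s^2+\sum_{a,b=1}^2g^{ab}(s)\,p_ap_b
\end{equation}
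and two linearly independent quadratic forms in $p_1,p_2$ with constant coefficients.
\end{Theorem}

\begin{proof}
By the second identity in \eqref{eq:key}, $\theta(\gamma)=\ell(\gamma)\,\ddd s$ for a function $s$ and a linear form $\ell$ depending on the point. Lemma \ref{l:alg} gives $\ell(e_1)\ne0$ and
\begin{equation}\label{eq:ell}
\ell(e_1)\,h_\gamma\,\ddd s=\ell(\gamma)\,h_1\,\ddd s .
\end{equation}
In particular, $h_\gamma$ is degenerate for $\gamma\in\ker\ell$, so $\Delta=\ell\Delta_2$ with $\Delta_2$ quadratic in $\gamma$. By Theorem \ref{t1}, the polynomial $\Delta^3/\ell^2=\ell\Delta_2^3$ depends on the point only through $s$. Its only linear factor whose multiplicity is not divisible by three is $\ell$. Hence the plane $\ker\ell$ depends only on $s$.

Let $\gamma(s)$ be a smooth section of $\ker\ell$. The function $G=F_{\gamma(s)}$ does not contain $p_s$, and
$$
\{F_1,G\}=\frac{\partial F_1}{\partial p_s}\,F_{\dot\gamma(s)} .
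$$
The left hand side has degree at most two in $p_s$. By \eqref{eq:ell} and $h_1(\ddd s,\ddd s)>0$, the coefficient of $p_s^3$ on the right is a nonzero multiple of $\ell(\dot\gamma)$. Thus $\ell(\dot\gamma)=0$, and $\ker\ell$ is constant. We may therefore assume that $F_2,F_3$ do not contain $p_s$.

Choose $y_1,y_2$ constant along the curves orthogonal to the level surfaces of $s$. Then $2F_1=a\,p_s^2+H_0(s,y,p_1,p_2)$. The binary forms $F_2,F_3$ are linearly independent at each point, so their Jacobian in $p_1,p_2$ is a nonzero form. The terms with $p_s^2$ in $\{F_1,F_k\}=0$, $k=2,3$, then give $a=a(s)$, and we normalise $a=1$. The remaining terms say that $F_2,F_3$ do not depend on $s$ and commute with $H_0$ for each fixed $s$. Moreover, $H_0,F_2,F_3$ are linearly independent at every point. Otherwise a combination of $K_2,K_3$ would be the identity on the level surface of $s$, and $K_2,K_3$ would commute.

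Fix $s=s_0$. The map $(H_0,F_2,F_3)$ sends each cotangent plane of the surface onto half of a nondegenerate quadratic cone in $\R^3$, with rank two for $p\neq0$. Three commuting functions on a four-dimensional symplectic manifold have rank at most two. So the derivatives of this map in $y$ are tangent to the cone, and the cone does not depend on $y$.

Hence the constant span of $H_0(s_0),F_2,F_3$ has a basis $Q_{11},Q_{12},Q_{22}$ with $Q_{11}Q_{22}=Q_{12}^2$ and $Q_{11},Q_{22}\ge0$. By unique factorisation, $Q_{ab}=l_al_b$ for independent linear functions $l_1,l_2$. They commute because their squares do, so we can choose $y$ with $l_a=p_a$. Now $F_2,F_3$ have constant coefficients. Since their Jacobian is nonzero, the equations $\{H_0,F_2\}=\{H_0,F_3\}=0$ show that $H_0$ does not depend on $y$, for every $s$.
\end{proof}

\begin{Remark}
Definiteness is essential here. Put $G=p_2^2+e^{2y_2}p_1^2$. For any function $f(s)$, the functions
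$$
p_1p_s+f'G,\qquad p_1(sp_s-y_1p_1-p_2)+(sf'-f)\,G,\qquad G
$$
form a system of rank one in which $\ddd s$ is null. The plane $\ker\ell$ depends on $s$, so this system is not of the form given in Theorem \ref{t4}.
\end{Remark}

We can now state the solution of the Eisenhart--St\"ackel problem for three-dimensional Riemannian metrics, with no assumption on the Killing tensors.

\begin{Theorem}\label{t5}
Let $F_1,F_2,F_3$ be functionally independent Poisson commuting functions on $T^*\mathsf M^3$, quadratic in momenta, with $F_1$ positive definite. Near each point of an open dense subset of $\mathsf M^3$, the rank $r$ is constant. Up to a constant linear change of the $F_i$ and a choice of coordinates, the system is then
\begin{itemize}
\item for $r=0$, a St\"ackel system;
\item for $r=1$, the function \eqref{eq:r1} together with two constant quadratic forms in $p_1,p_2$;
\item for $r=2$, the triple $H,F,p_3^2$ given by \eqref{eq:HF} for one of the families {\rm(a)}, {\rm(b)} of Theorem \ref{t3};
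\item for $r=3$, the system \eqref{eq:main} associated with a cubic surface.
\end{itemize}
Conversely, each of these triples is in involution. In particular, if the system has no local linear integrals commuting with all $F_i$, then near almost every point it is either of St\"ackel type or given by \eqref{eq:main}.
\end{Theorem}

\begin{proof}
The rank is lower semicontinuous, so it is locally constant on an open dense subset. If $r=0$, the operators $K_i$ commute and are self-adjoint for a Riemannian metric, so they are simultaneously diagonalisable. By \cite{KM,AM}, functionally independent commuting quadratic integrals that are simultaneously diagonalisable at every point come from the St\"ackel construction near almost every point. The cases $r=1,2,3$ are Theorems \ref{t4}, \ref{t3} and \ref{t2}. The converse is classical for $r=0$, obvious for $r=1$, and contained in Theorems \ref{t3} and \ref{t2} for $r=2,3$.
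\end{proof}

\end{document}
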